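\documentclass[letterpaper,11pt]{article}
\usepackage[hmargin=1in,vmargin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algorithmic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{restated}[1]{\begin{trivlist}
  \item[\hskip\labelsep{\bf Theorem~\ref{#1}} (Restated)]\itshape}{\end{trivlist}}

\newcommand{\OPT}{\mathit{OPT}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\cQ}{\mathcal{Q}}

\title{\vspace{-1cm}Approximating Capacitated Vehicle Routing by Matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  M\"omke and Svensson showed, for the TSP on graphic metrics, that a
  matching can decide which edges to remove as well as which edges to add.
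  We use a matching in a loosely similar way for capacitated vehicle routing in arbitrary
  metrics. Starting from a doubled spanning tree, a single matching inserts
  edges that lead towards the depot and thereby allows tree edges to be
  removed. The resulting tour is short precisely when the radial lower
  bound is close to the optimum, which is the hard case for tour
  partitioning.

  For unit demands and for splittable demands we obtain a
  $9/4$-approximation algorithm, where the best previous guarantee known to
  us is about $2.4997$. For unsplittable demands we obtain a combinatorial
  $3$-approximation algorithm and, with an additional rounding step, a
  guarantee below $2.906$. All previous guarantees known to us for this
  version exceed $3.1$.
\end{abstract}

\section{Introduction}\label{sec:intro}

The capacitated vehicle routing problem (CVRP) has been a central problem of
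combinatorial optimization since Dantzig and Ramser~\cite{DR59} introduced it
in 1959. Customers in a metric space are to be served from a depot by
vehicles of bounded capacity, and the total length of the routes is to be
minimized. In the \emph{unit-demand} version all customers have the same
demand. In the \emph{splittable} version a demand may be shared among
several vehicles, and in the \emph{unsplittable} version it may not. Each
version contains the metric TSP and is therefore APX-hard.

The classical algorithm, due to Haimovich \& Rinnooy Kan~\cite{HR85} and
Altinkemer \& Gavish~\cite{AG87,AG90}, computes a traveling salesman tour and
cuts it into pieces that fit into a vehicle. Joining the pieces to the depot
costs at most the \emph{radial bound} $\rad$, a lower bound on the optimum,
or twice that amount if demands are unsplittable. An $\alpha$-approximation
algorithm for the TSP thus gives the guarantees $\alpha+1$ and $\alpha+2$.
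With Christofides' algorithm~\cite{Chr76} these are $2.5$ and $3.5$.

Progress beyond these ratios has been slow. Bompadre et al.~\cite{BDO06}
gained a term that vanishes as the capacity grows. The first constant
improvement came from Blauth, Traub \& Vygen~\cite{BTV23}. They observed that
tour partitioning can only be tight if $\rad$ is very close to the optimum,
and they showed how to find a better tour for such instances. Their
guarantees are $\alpha+1-\varepsilon$ and $\alpha+2-2\varepsilon$, with
$\varepsilon$ about $1/3000$ for $\alpha=3/2$. For unsplittable demands,
Friggstad et al.~\cite{FMRS22} treated large demands separately and reached
$3.25$ combinatorially and $3.194$ by linear programming. Zhao \&
Xiao~\cite{ZX26} lowered the latter to about $3.18$. As far as we know, it
has remained open whether the ratio $5/2$ can be improved by more than a
minute amount in general metrics, and whether a ratio of $3$ or less is
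attainable for unsplittable demands.

\paragraph{Our Results and Overview of Techniques.}
We answer both questions affirmatively.

\begin{theorem}\label{thm:unit}
  There is a polynomial time $9/4$-approximation algorithm for unit-demand
  CVRP and for splittable CVRP. More generally, an $\alpha$-approximation
  algorithm for the metric TSP yields the guarantee $(\alpha+3)/2$.
\end{theorem}

The theorem rests on a new algorithm for the tour. We compare its output
with the optimum $\OPT$ of the routing instance, in any of the three
versions.

\begin{theorem}\label{thm:tour}
  Given a CVRP instance, one can compute in polynomial time a tour through
  the depot and all customers of length at most $3\,\OPT-2\,\rad$.
\end{theorem}

Thus, if $\rad=(1-\delta)\OPT$, the tour has length at most
$(1+2\delta)\OPT$. This is the kind of statement proved in~\cite{BTV23}, now
with a linear dependence on $\delta$ and a small constant. The algorithm
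needs only a minimum spanning tree and one maximum weight matching.

Our use of a vertex order to ensure connectivity is loosely inspired by
the work of M\"omke \& Svensson~\cite{MS11} on graphic
TSP. They pair edges of a depth-first-search tree with back-edges, so that a
tree edge may be deleted as long as its partner is present. A perfect
matching in a gadget graph then corrects the parities, and it does so partly
by deleting edges. Their pairing is designed for unweighted graphs. In a
routing instance, however, the depot supplies a natural replacement for the
search tree, namely the order of the customers by their distance from it. Any
edge from a customer to an earlier vertex can act as a partner, because
following such edges leads to the depot.

In Section~\ref{sec:framework} we turn this into a framework for general
metrics. Every customer receives a \emph{price}, and the prices add up to the
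length of a minimum spanning tree. A \emph{skeleton} is an Eulerian
multigraph in which every customer that it touches has a partner edge. Adding
a skeleton to the doubled tree allows us to remove doubled tree edges worth
at least the prices of these customers. Section~\ref{sec:matching} shows that
the best trade-off between added and removed edges is a matching problem. In
Section~\ref{sec:algorithms} we extract a good skeleton from an optimal
routing solution. When $\rad$ is close to $\OPT$, the optimal routes move
almost monotonically away from the depot and back, and the customers that
violate monotonicity have small total price.

Several ingredients have precedents. Splitting an optimal route at its
farthest customer and measuring its detour is from~\cite{BTV23}. Charging the
non-monotone parts of a path to its detour goes back to Blum et
al.~\cite{BCK07} and Friggstad \& Swamy~\cite{FS14}, and~\cite{BTV23} also
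combines monotone walks with a forest. There the ends of the walks are
located by a clustering step. Our matching chooses and pairs them by itself,
and the prices make the cost of the forest linear. Deleting tree edges and
reconnecting by a doubled forest was introduced for the path TSP by Seb\H{o}
\& van Zuylen~\cite{SZ19}, and our prices are the Kruskal charges that
Li~\cite{Li26} uses to analyze such a reconnection. Dahlmeier et
al.~\cite{DLPV26} combine removable pairings with minimum cost even covers
for graphic multi-depot TSP.

The tour of Theorem~\ref{thm:tour} is even more useful for unsplittable
demands, where the radial bound is paid twice. In
Section~\ref{sec:unsplittable} we combine it with the rounding scheme
of~\cite{FMRS22}.

\begin{theorem}\label{thm:unsplittable}
  Unsplittable CVRP has a combinatorial $3$-approximation algorithm. For
  every fixed $\varepsilon>0$, it also has a deterministic polynomial time
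  approximation algorithm with guarantee $5/2+\ln(3/2)+\varepsilon$. For
  small $\varepsilon$ this is less than $2.906$.
\end{theorem}

\section{Preliminaries}\label{sec:prelim}

\paragraph{Routes and the Radial Bound.}
An instance consists of a finite set $V$ with a metric $c$, a depot $r\in V$,
and a demand $q_v\in(0,1]$ for each customer $v\in U=V\setminus\{r\}$.
Distinct points may have distance zero. The vehicle capacity is scaled to
$1$, so in the unit-demand version $q_v=1/k$ for an integer $k$. We write
$n=|U|$ and $d(v)=c(r,v)$, and $c(F)$ denotes the total length of a multiset
$F$ of edges.

A \emph{route} is a closed walk $r,v_1,\dots,v_m,r$ through $m\ge1$ distinct
customers. A solution is a family of routes that together deliver all
demands, where each route delivers at most $1$ in total to the customers it
visits. Except in the splittable version, every customer is served by a
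single route. A \emph{tour} is a connected Eulerian multigraph on $V$. By the
triangle inequality, a tour can be shortcut to a route through any nonempty
set of customers without increasing its length.

The \emph{height} $h(Q)$ of a route $Q$ is the largest value of $d$ on $Q$.
For $S\subseteq U$ let
\[
  \rad(S)=2\sum_{v\in S}q_v\,d(v),\qquad\text{and let}\qquad \rad=\rad(U).
\]

\begin{lemma}[\cite{HR85}]\label{lem:radial}
  Every solution $\cQ$ satisfies
  $\rad\le\sum_{Q\in\cQ}2h(Q)\le\sum_{Q\in\cQ}c(Q)$. Moreover, there is a
  tour of length at most $\OPT$.
\end{lemma}

\begin{proof}
  Let $q_{v,Q}$ be the amount that $Q$ delivers to $v$. Then
  $\sum_v q_{v,Q}\,d(v)\le h(Q)$, and summing over $Q$ gives the first
  inequality. The second is the triangle inequality. Finally, the routes of
  an optimal solution together form a tour.
\end{proof}

\paragraph{Tour Partitioning.}
We use the following known bounds. Part~(a) is from~\cite{HR85,AG90}.
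Part~(b) is from~\cite{AG87} for $\delta=0$, and in general it is a weak form
of a lemma in~\cite{FMRS22}. Appendix~\ref{app:partition} contains a proof.

\begin{lemma}\label{lem:partition}
  Given a tour of length $\tau$, the following can be computed in polynomial
  time.
  \begin{itemize}
  \item[(a)] For unit or splittable demands, a solution of length at most
    $\tau+\rad$.
  \item[(b)] For unsplittable demands, any $S\subseteq U$ and any
    $\delta\in[0,1)$, routes serving $S$ of total length at most
    \[
      \tau+\frac{1}{1-\delta}\Bigl(\rad(\{v\in S:q_v\le\delta\})
        +2\,\rad(\{v\in S:q_v>\delta\})\Bigr).
    \]
  \end{itemize}
\end{lemma}

\paragraph{Spanning Trees and Thresholds.}
Consider a connected multigraph with nonnegative edge lengths, and let
$\kappa(t)$ be the number of components of the spanning subgraph formed by
the edges of length at most $t$. Kruskal's algorithm selects exactly
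$\kappa(t)-1$ edges that are longer than $t$. Hence a minimum spanning tree
has length
\begin{equation}\label{eq:mst}
  \int_0^\infty\bigl(\kappa(t)-1\bigr)\,dt .
\end{equation}
Throughout, $T$ is a minimum spanning tree of the complete graph on $V$, and
$G_t$ is the graph on $V$ consisting of all edges of length at most $t$. The
edges of $T$ of length at most $t$ form a forest with the same components as
$G_t$.

\section{Approximation Framework}\label{sec:framework}

Fix a linear order $\prec$ on $V$ that begins with $r$ and in which $d$ is
nondecreasing. If $u\prec v$, we say that $u$ is \emph{earlier} than $v$. The
\emph{first} vertex of a set is its earliest one.

Two copies of $T$ form a tour. We wish to add edges to this tour and to
remove a large part of $T$ in return. The next definition specifies what may
be added and how much it allows us to remove.

\begin{definition}[Prices and skeletons]\label{def:skeleton}
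  The \emph{price} $b(v)$ of a customer $v$ is the least $t\ge0$ such that
  the component of $v$ in $G_t$ contains a vertex earlier than $v$. We write
  $b(Z)=\sum_{v\in Z}b(v)$.

  A \emph{skeleton} is a multiset $C$ of edges such that
  \begin{itemize}
  \item every customer has degree $0$ or $2$ in $C$; and
  \item every customer of degree $2$ is joined by an edge of $C$ to an
    earlier vertex.
  \end{itemize}
  With $Z(C)$ denoting the set of customers of degree $0$, the \emph{value}
  of $C$ is
  \[
    \val(C)=c(C)+2\,b(Z(C)).
  \]
\end{definition}

For a customer $v$ and $t\ge0$, the definition says that
\begin{equation}\label{eq:price}
  b(v)>t\quad\Longleftrightarrow\quad
  v\text{ is the first vertex of its component in }G_t .
\end{equation}
The prices can be read off from Kruskal's algorithm: when an edge merges two
components, the later of their two first vertices receives the length of that
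edge as its price. In particular $b(U)=c(T)$, and the empty skeleton has the
value $2c(T)$ of the doubled tree.

\begin{theorem}\label{thm:framework}
  Given a skeleton $C$, one can find in polynomial time a subset
  $F\subseteq T$ such that $C$ together with two copies of $F$ is a tour of
  length at most $\val(C)$.
\end{theorem}

We first establish two properties of the prices. The first says that they pay
for attaching any set of customers to the other vertices, and it gives the
theorem. The second says that they do not overpay if the customers can be
attached to earlier vertices. It will be needed in
Section~\ref{sec:algorithms}.

\begin{lemma}\label{lem:prices}
  Let $Z\subseteq U$.
  \begin{itemize}
  \item[(a)] One can find in polynomial time a set $F\subseteq T$ with
    $c(F)\le b(Z)$ that connects every vertex of $Z$ to $V\setminus Z$.
  \item[(b)] If $R$ is a multiset of edges that connects every $v\in Z$ to
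    some vertex earlier than $v$, then $b(Z)\le c(R)$.
  \end{itemize}
\end{lemma}

\begin{proof}
  For $t\ge0$ let $Z_t=\{v\in Z:b(v)>t\}$, so that
  $b(Z)=\int_0^\infty|Z_t|\,dt$.

  (a) Identify all vertices of $V\setminus Z$ in $T$, and let $F$ be a
  minimum spanning tree of the resulting connected multigraph. Consider the
  components formed in this multigraph by the edges of length at most $t$.
  One of them contains the identified vertex. Each of the others is a
  component of $G_t$ that lies inside $Z$, and by~\eqref{eq:price} its first
  vertex belongs to $Z_t$. Thus $\kappa(t)-1\le|Z_t|$, and~\eqref{eq:mst}
  gives $c(F)\le b(Z)$.

  (b) Fix $t$. By~\eqref{eq:price}, every vertex of $Z_t$ is the first vertex
  of its component in $G_t$. Add to $G_t$, one at a time, the edges of $R$
  that are longer than $t$. Each addition merges at most two components, so
  at most one vertex ceases to be first in its component. The final graph
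  contains all edges of $R$, and therefore no vertex of $Z$ is first in its
  component any more. It follows that $|Z_t|\le|\{e\in R:c(e)>t\}|$.
  Integrating over $t$ yields $b(Z)\le c(R)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:framework}]
  Let $Z=Z(C)$. All customers have even degree in $C$, and hence so does the
  depot. A customer outside $Z$ has an edge of $C$ to an earlier vertex,
  which is either $r$ or another customer outside $Z$. By induction along
  $\prec$, the multigraph $C$ connects every vertex of $V\setminus Z$ to $r$.

  Now take the set $F$ from Lemma~\ref{lem:prices}(a). Adding two copies of
  $F$ to $C$ preserves all parities and connects the vertices of $Z$ to the
  rest. The result is a tour of length
  $c(C)+2c(F)\le c(C)+2b(Z)=\val(C)$.
\end{proof}

\section{Finding a Skeleton by Maximum Weight Matching}\label{sec:matching}

It remains to choose the skeleton. Since the saving is a sum of prices of
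individual customers, and both conditions of Definition~\ref{def:skeleton}
are local, a small gadget suffices.

We build a graph $H$ with two nodes $v^-$ and $v^+$ for every customer $v$.
The node $v^-$ is reserved for the edge that leads from $v$ to an earlier
vertex. The edges of $H$ and their costs are as follows.
\begin{itemize}
\item For each customer $v$ there is an \emph{inner} edge $\{v^-,v^+\}$ of
  cost $2b(v)$.
\item For each pair of customers $u\prec v$ there are two \emph{outer} edges
  $\{u^+,v^-\}$ and $\{u^+,v^+\}$, each of cost $c(u,v)$.
\end{itemize}
A node that a matching leaves exposed will stand for an edge to the depot.
Accordingly, we put $d(v^-)=d(v^+)=d(v)$, and we define the cost of a
matching $M$ of $H$ as the total cost of its edges plus the sum of $d(a)$
over all exposed nodes $a$.

\begin{lemma}\label{lem:matching}
  A skeleton of minimum value can be found by one maximum weight matching
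  computation in $H$.
\end{lemma}

\begin{proof}
  Let $M$ be a matching of $H$. Form $C$ by taking an edge $\{u,v\}$ for each
  outer edge of $M$ between nodes of $u$ and $v$, and an edge $\{r,v\}$ for
  each exposed node of $v$. If the inner edge of $v$ is in $M$, then $v$ has
  degree $0$ in $C$. Otherwise each of its two nodes contributes one edge, so
  $v$ has degree $2$. In that case $v^-$ is exposed or is matched to some
  $u^+$ with $u\prec v$, and either way $v$ is joined to an earlier vertex.
  Hence $C$ is a skeleton, and $\val(C)$ equals the cost of $M$.

  Conversely, let $C$ be a skeleton. For each $v\in Z(C)$ put the inner edge
  of $v$ into $M$. At every other customer $v$, assign to $v^-$ one edge of
  $C$ that leads to an earlier vertex, and assign the second edge at $v$ to
  $v^+$. An edge $\{u,v\}$ of $C$ between customers $u\prec v$ is necessarily
  assigned to $u^+$ at $u$. The two nodes to which it is assigned therefore
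  form an outer edge of $H$, which we put into $M$. Nodes that are assigned
  an edge to the depot stay exposed. Every node is used at most once, so $M$
  is a matching, and its cost is $\val(C)$.

  It is thus enough to find a matching of minimum cost. Give each edge
  $e=\{a,a'\}$ of $H$ the weight $d(a)+d(a')-\mathrm{cost}(e)$. The cost of a
  matching is $2\sum_{v\in U}d(v)$ minus its weight, and a matching of
  maximum weight can be computed in polynomial time~\cite{Edm65}.
\end{proof}

\section{Improved Approximation Algorithms}\label{sec:algorithms}

We begin by bounding the length of the tour that the framework produces. We
then combine this tour with Christofides' tour to handle unit and splittable
demands.

\subsection{A Tour for Instances with a Large Radial Bound}

The procedure is summarized in Algorithm~\ref{alg:tour}. It does not look at
the demands, which enter only through the analysis.

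\begin{algorithm}[h]
\begin{algorithmic}[1]
\REQUIRE A metric $c$ on $V$ and a depot $r\in V$.
\STATE Order the vertices by their distance from $r$.
\STATE Compute a minimum spanning tree $T$ and the prices $b$.
\STATE Find a skeleton $C$ of minimum value by Lemma~\ref{lem:matching}.
\STATE Return the tour that Theorem~\ref{thm:framework} constructs from $C$.
\end{algorithmic}
\caption{}
\label{alg:tour}
\end{algorithm}

\begin{lemma}\label{lem:value}
  Let $\cQ$ be a family of routes such that every customer lies on at least
  one of them. Then there is a skeleton $C$ with
  \[
    \val(C)\le\sum_{Q\in\cQ}\bigl(3\,c(Q)-4\,h(Q)\bigr).
  \]
\end{lemma}

\begin{proof}
  We shortcut each route so that it moves monotonically away from the depot
  and back, and we bound the prices of the customers that are skipped.

  Consider a route $Q\in\cQ$, and let $p$ be its last vertex in the order
  $\prec$. Then $d(p)=h(Q)$, and $Q$ consists of two paths from $r$ to $p$.
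  Let $P=(w_0,\dots,w_s)$ be one of them, with $w_0=r$ and $w_s=p$. Call
  $w_i$ \emph{kept} if $w_i\prec w_j$ for all $j>i$, and \emph{skipped}
  otherwise. Both $r$ and $p$ are kept, and the kept vertices appear on $P$
  in increasing order.

  \begin{claim}\label{claim:skipped}
    There is a set $R(P)$ of edges of $P$ that connects every skipped vertex
    of $P$ to an earlier vertex and satisfies $c(R(P))\le c(P)-d(p)$.
  \end{claim}

  \begin{proof}[Proof of Claim]
    For $1\le i\le s$ define the detour of the $i$th edge as
    \[
      \rho_i=c(w_{i-1},w_i)+d(w_{i-1})-d(w_i).
    \]
    The triangle inequality gives $\rho_i\ge0$, and the detours add up to
    $c(P)-d(p)$.

    Let $w_j$ and $w_\ell$ be consecutive kept vertices with $\ell>j+1$, and
    let $j<i<\ell$. The earliest vertex among $w_i,\dots,w_s$ is kept. As the
    kept vertices increase along $P$, this vertex is $w_\ell$. Hence
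    $w_\ell\prec w_i$. We put the subpath $w_{j+1},\dots,w_\ell$ into $R(P)$.
    It connects each of $w_{j+1},\dots,w_{\ell-1}$ to the earlier vertex
    $w_\ell$. Because $d(w_\ell)\le d(w_{j+1})$, its length is
    \[
      \sum_{i=j+2}^{\ell}c(w_{i-1},w_i)
      =\sum_{i=j+2}^{\ell}\rho_i+d(w_\ell)-d(w_{j+1})
      \le\sum_{i=j+2}^{\ell}\rho_i .
    \]
    The subpaths obtained from different pairs $(j,\ell)$ are edge-disjoint.
    Summing over these pairs proves the claim.
  \end{proof}

  Let $Q'$ be obtained from $Q$ by shortcutting the skipped vertices of both
  paths. The customers of $Q'$ first increase and then decrease with respect
  to $\prec$, where either part may be trivial. We call such a route a
  \emph{hill}. Shortcutting a customer of a hill leaves a hill, unless no
  customer remains.

  If a customer lies on several of the hills $Q'$, we shortcut it in all of
  them but one, and we discard routes that become empty. Let $C$ be the
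  multiset of edges of the remaining hills. Every customer has degree $0$ or
  $2$ in $C$, and on a hill every customer has an earlier neighbor. So $C$ is
  a skeleton, and the triangle inequality gives
  \begin{equation}\label{eq:length}
    c(C)\le\sum_{Q\in\cQ}c(Q).
  \end{equation}

  A customer in $Z(C)$ lies on some route of $\cQ$ but on none of the hills
  $Q'$, so it was skipped on one of the paths $P$. Let $R$ be the multiset
  union of the sets $R(P)$ over both paths of all routes. By
  Claim~\ref{claim:skipped}, $R$ connects every customer of $Z(C)$ to an
  earlier vertex. Lemma~\ref{lem:prices}(b) now yields
  \begin{equation}\label{eq:prices}
    b(Z(C))\le c(R)\le\sum_{Q\in\cQ}\bigl(c(Q)-2h(Q)\bigr).
  \end{equation}
  Adding twice~\eqref{eq:prices} to~\eqref{eq:length} completes the proof.
\end{proof}

\begin{restated}{thm:tour}
  Given a CVRP instance, one can compute in polynomial time a tour through
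  the depot and all customers of length at most $3\,\OPT-2\,\rad$.
\end{restated}

\begin{proof}
  Run Algorithm~\ref{alg:tour}. By Theorem~\ref{thm:framework} and
  Lemma~\ref{lem:matching}, its tour is no longer than the value of any
  skeleton. Apply Lemma~\ref{lem:value} to an optimal solution $\cQ$. All
  demands are positive, so every customer lies on a route of $\cQ$. Using
  Lemma~\ref{lem:radial}, the length of the tour is at most
  \[
    3\,\OPT-2\sum_{Q\in\cQ}2h(Q)\le3\,\OPT-2\,\rad .\qedhere
  \]
\end{proof}

\subsection{Unit and Splittable Demands}

Partitioning the tour of Algorithm~\ref{alg:tour} costs at most
$3\,\OPT-\rad$, which improves as $\rad$ grows. The classical bound
$\alpha\,\OPT+\rad$ moves in the opposite direction, so we take the better of
the two.

\begin{restated}{thm:unit}
  There is a polynomial time $9/4$-approximation algorithm for unit-demand
  CVRP and for splittable CVRP. More generally, an $\alpha$-approximation
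  algorithm for the metric TSP yields the guarantee $(\alpha+3)/2$.
\end{restated}

\begin{proof}
  Compute one tour with Algorithm~\ref{alg:tour} and one with the TSP
  algorithm, and let $\tau$ be the length of the shorter one. By
  Theorem~\ref{thm:tour} and Lemma~\ref{lem:radial},
  \begin{equation}\label{eq:twotours}
    \tau\le\min\bigl\{\,3\,\OPT-2\,\rad,\ \alpha\,\OPT\,\bigr\}.
  \end{equation}
  We bound the minimum by the average of its two terms.
  Lemma~\ref{lem:partition}(a) then gives a solution of length at most
  \[
    \tau+\rad
    \le\frac{3\,\OPT-2\,\rad}{2}+\frac{\alpha\,\OPT}{2}+\rad
    =\frac{\alpha+3}{2}\,\OPT .
  \]
  Christofides' algorithm has $\alpha=3/2$, and the ratio becomes $9/4$.
\end{proof}

\section{Unsplittable Demands}\label{sec:unsplittable}

For unsplittable demands, Lemma~\ref{lem:partition}(b) charges small
customers essentially once and large customers twice. Following Friggstad et
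al.~\cite{FMRS22}, we first serve a part of the large customers by rounding a
set cover relaxation. With our tour, it is best to leave each of them
unserved with probability about $2/3$.

\subsection{Serving Large Customers}

Fix a rational constant $\delta\in(0,1/2]$, and let
$B=\{v\in U:q_v>\delta\}$. Let $\mathcal S$ be the family of nonempty subsets
of $B$ with total demand at most $1$. Each such set has fewer than $1/\delta$
elements. We can therefore list $\mathcal S$ in polynomial time, together
with the length $c_S$ of a shortest route through each $S\in\mathcal S$.
Consider the linear program
\[
  \min\sum_{S\in\mathcal S}c_Sx_S\qquad\text{subject to}\qquad
  \sum_{S\ni v}x_S\ge1\ \text{ for }v\in B,\qquad x\ge0 .
\]
Shortcutting each route of an optimal solution to the large customers it
serves shows that the optimum of this program is at most $\OPT$.

\begin{lemma}\label{lem:large}
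  Let $\gamma\ge\ln(3/2)$ be rational. One can find in polynomial time
  feasible routes that serve all customers of $B$ except for a set
  $B'\subseteq B$, and whose total length $L$ satisfies
  \[
    L+\frac{2}{1-\delta}\,\rad(B')
    \le\gamma\,\OPT+\frac{4}{3(1-\delta)}\,\rad(B).
  \]
\end{lemma}

\begin{proof}
  Let $x$ be an optimal solution of the linear program. Select every
  $S\in\mathcal S$ independently with probability $\min\{1,\gamma x_S\}$, and
  use a shortest route for each selected set. A customer that belongs to
  several selected sets is served by one of them. The expected total length
  is at most $\gamma\,\OPT$. A customer $v\in B$ belongs to no selected set
  with probability
  \[
    \prod_{S\ni v}\bigl(1-\min\{1,\gamma x_S\}\bigr)
    \le\exp\Bigl(-\gamma\sum_{S\ni v}x_S\Bigr)\le e^{-\gamma}\le\frac23 .
  \]
  The claimed inequality therefore holds in expectation. If the decisions for
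  some of the sets are fixed, the conditional expectation of its left-hand
  side is again given by such sums and products and can be computed in
  polynomial time. Fixing the decisions one at a time without increasing this
  quantity gives a deterministic algorithm.
\end{proof}

\subsection{Approximation Algorithms for Unsplittable CVRP}

\begin{restated}{thm:unsplittable}
  Unsplittable CVRP has a combinatorial $3$-approximation algorithm. For
  every fixed $\varepsilon>0$, it also has a deterministic polynomial time
  approximation algorithm with guarantee $5/2+\ln(3/2)+\varepsilon$. For
  small $\varepsilon$ this is less than $2.906$.
\end{restated}

\begin{proof}
  For the first statement, apply Lemma~\ref{lem:partition}(b) with $S=U$ and
  $\delta=0$ to the tour of Algorithm~\ref{alg:tour}. The resulting solution
  has length at most $(3\,\OPT-2\,\rad)+2\,\rad=3\,\OPT$.

  For the second statement, let $\tau$ be the length of the shorter of
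  Christofides' tour and the tour of Algorithm~\ref{alg:tour}.
  Inequality~\eqref{eq:twotours} holds with $\alpha=3/2$. Weighting its two
  terms by $2/3$ and $1/3$, we get
  \begin{equation}\label{eq:fourthirds}
    \tau\le\frac52\,\OPT-\frac43\,\rad .
  \end{equation}
  Take the routes of Lemma~\ref{lem:large}, and serve the remaining customers
  $S=(U\setminus B)\cup B'$ by Lemma~\ref{lem:partition}(b). The total length
  is at most
  \begin{align*}
    L+\tau+\frac{\rad(U\setminus B)+2\,\rad(B')}{1-\delta}
    &\le\gamma\,\OPT+\tau+\frac{\rad(U\setminus B)+\frac43\rad(B)}{1-\delta}\\
    &\le\gamma\,\OPT+\tau+\frac{4\,\rad}{3(1-\delta)}\\
    &\le\Bigl(\gamma+\frac52+\frac{4\delta}{3(1-\delta)}\Bigr)\OPT .
  \end{align*}
  The last step uses~\eqref{eq:fourthirds} and $\rad\le\OPT$. Choosing
  $\delta$ small and $\gamma$ close to $\ln(3/2)=0.40546\ldots$ gives the
  guarantee. For example, $\gamma=0.4055$ and $\delta=1/3000$ give a ratio
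  below $2.906$.
\end{proof}

\section{Conclusions}

We have shown that letting a matching remove tree edges is effective in
general metrics once the vertices carry a suitable order. In vehicle routing
the distance to the depot provides this order, and it works best on the
instances where tour partitioning is weakest. This leads to the guarantee
$9/4$ for unit and splittable demands, and to a guarantee below $2.906$ for
unsplittable demands.

We do not determine the best possible ratios. Our analysis for unit demands
is worst when $\rad=\frac34\OPT$. It pays for the non-monotone parts of the
optimal routes once in the skeleton and twice more in the forest. A tour of
length at most $2\,\OPT-\rad$ would give a $2$-approximation algorithm, and we
leave open whether such a tour can be found in polynomial time.

\appendix

\section{Omitted Proofs}

\subsection{Proof of Lemma~\ref{lem:partition}}\label{app:partition}

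In part~(a) let $S=U$ and $\delta=0$. We may assume $S\neq\emptyset$. Shortcut
the tour to a route $r,v_1,\dots,v_m,r$ through $S$. Represent $v_j$ by the
interval $I_j=[s_{j-1},s_j)$, where $s_j=q_{v_1}+\dots+q_{v_j}$. For an offset
$\theta\in[0,1-\delta)$, place marks at the points $\theta+i(1-\delta)$ for
$i=0,1,2,\dots$. Call $v_j$ \emph{marked} if $I_j$ contains a mark. If
$\theta$ is uniformly distributed, then $v_j$ is marked with probability at
most $q_{v_j}/(1-\delta)$.

At every marked customer $v$, insert the trip from $v$ to $r$ and back, which
has length $2d(v)$. The closed walk then decomposes into routes. Each marked
customer is the last customer of one route and the first customer of the next,
and every unmarked customer lies on exactly one route.

\paragraph{Part (a).}
Every interval $I_j$ has length at most $1$ and thus contains at most one
mark. The marks divide $[0,s_m)$ into pieces of length at most $1$, and we let
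each route deliver the demand in the corresponding piece. This is a feasible
splittable solution of expected length at most $\tau+\rad$.

For unit demands $1/k$, choose $\theta$ uniformly from
$\{0,1/k,\dots,(k-1)/k\}$ instead. Each customer is marked with probability
$1/k$. Every mark in $[0,s_m)$ is the left endpoint of an interval $I_j$, so
no demand is split.

\paragraph{Part (b).}
The unmarked customers of a route occupy a half-open interval without a mark,
so their total demand is less than $1-\delta$. A marked customer $v$ with
$q_v\le\delta$ is served by the route that ends at $v$, which then carries at
most $1$. A marked customer $v$ with $q_v>\delta$ is served by a separate
route of length $2d(v)$. A marked customer therefore adds $2d(v)$ to the
length in the first case and $4d(v)$ in the second. Taking expectations gives
the stated bound.

\paragraph{Choosing the offset.}
In all cases the length depends only on the set of marked customers. As
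$\theta$ ranges over $[0,1-\delta)$, this set changes only at the $O(m)$
values $s_j \bmod (1-\delta)$. Trying all resulting sets finds a solution that
is no longer than the expectation. \hfill$\square$

\end{document}
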